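\documentclass[11pt, a4paper]{amsart}
\usepackage{mathrsfs}
\usepackage{amssymb}
\usepackage{enumitem}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{problem}[prop]{Problem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\se}{\subseteq}
\newcommand{\lra}{\longrightarrow}
\newcommand{\inv}{^{-1}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm b}}
\newcommand{\Hc}{\mathrm{H}_{\mathrm c}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
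\newcommand{\sU}{\mathscr{U}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}
\title[Bounded characteristic classes]{Bounded characteristic classes\\ without measurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in terms of continuous cohomology, the bounded characteristic classes of flat $\SL_n(\RR)$- and $\SL_n(\CC)$-bundles in all degrees below $n$. No regularity is assumed. Every such class is rigid, and over each finitely generated field it is obtained by Galois conjugation from a continuous class of no larger norm.

Over an arbitrary field of positive characteristic, we prove that the whole bounded cohomology of $\SL_n$ vanishes in the same range of degrees.
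\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
Let $G$ be a Lie group. A real characteristic class of flat $G$-bundles is an element $\alpha$ of the cohomology $\HH^q(G)$ of the \emph{abstract} group $G$. If $\alpha$ has a bounded representative, then it satisfies a Milnor--Wood inequality: its value on any flat bundle over a closed oriented $q$-manifold is at most a constant times the simplicial volume~\cite{Gromov}.

The familiar examples come from the continuous cohomology $\Hc^q(G)$, and Dupont's boundedness conjecture~\cite{Dupont79} is the assertion that all continuous classes of a semi-simple group are bounded. This paper is about the converse. \emph{Which characteristic classes are bounded, when neither continuity nor measurability is required?}

\begin{defn*}
The \textbf{norm} $\|\alpha\|\in[0,\infty]$ of $\alpha\in\HH^q(G)$ is the infimum of the sup-norms of the cocycles representing $\alpha$. The class is \textbf{bounded} if its norm is finite, that is, if it comes from the bounded cohomology $\Hb^q(G)$. For a class in $\Hc^q(G)$, the infimum is taken over continuous cocycles.
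\end{defn*}

Coefficients are always real, and groups are discrete except in the notation $\Hc$.

\begin{rems*}
(a)~By the Hahn--Banach theorem, $\|\alpha\|$ is the best constant $C$ such that $|\langle\alpha,z\rangle|\leq C\|z\|$ for all cycles $z$, where $\|z\|$ is the $\ell^1$-norm.

\smallskip
(b)~Let $G$ be $\SL_n(\RR)$ or $\SL_n(\CC)$. The stabilisers in its Furstenberg boundary $B$ are solvable. Hence $\Hb^\bullet(G)$ is computed by the bounded invariant functions on the powers of $B$, defined \emph{everywhere}. Monod's equivariant liftings~\cite{Monod_lift} turn each continuous bounded class into such a strict cocycle, which is moreover measurable. Our question is whether the non-measurable strict cocycles give any further characteristic classes.

\smallskip
(c)~Without boundedness there is a profusion of further classes. For $n\geq3$, already $\HH^2(\SL_n(\CC))=\Hom(K_2(\CC),\RR)$ has cardinality $2^{2^{\aleph_0}}$, whilst the continuous cohomology vanishes in that degree.
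\end{rems*}

There is one evident source of non-measurable bounded cocycles. The Bloch--Wigner dilogarithm $D$ is the only measurable solution of the five-term equation, up to scalars~\cite{Bloch}; but $D\circ\sigma$ is a bounded solution for every field automorphism $\sigma$ of $\CC$. We shall see that, up to the rank, Galois conjugation accounts for all bounded characteristic classes.

\subsection{Fields of characteristic zero}
The first result has nothing to do with the topology of $\RR$ or $\CC$. For a field $k$ of characteristic zero, write $k_0$ for the subfield of elements algebraic over $\QQ$.

\begin{thmintro}\label{thm:zero}
Let $k$ be a field of characteristic zero and let $\alpha\in\HH^q(\SL_n(k))$ be a bounded class, where $q<n$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\alpha$ vanishes on $\SL_n(k_0)$, then $\alpha=0$.
\item Let $\pi$ be a finitely generated group. If $\varrho,\varrho'\colon\pi\to\SL_n(k)$ lie in the same connected component of the $k$-scheme $\Hom(\pi,\SL_n)$, then $\varrho^*\alpha=\varrho'^*\alpha$.
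\end{enumerate}
\end{thmintro}

Thus \emph{a bounded class is automatically rigid}. In particular, it takes only finitely many values on the flat bundles over a given compact manifold.

\begin{rem}\label{rem:sharp}
The range is optimal for every even $n$: statement~(i) fails for $q=n$ and $k=\QQ(t)$. See Section~\ref{sec:cor}.
\end{rem}

\subsection{The case of Lie groups}
Let $F$ be $\RR$ or $\CC$. Consider finitely many field embeddings $\sigma_j\colon F\to F_j$, not necessarily continuous, where each $F_j$ is again $\RR$ or $\CC$. They define a homomorphism
$$\sigma\colon\SL_n(F)\lra \SL_n(F_1)\times\cdots\times\SL_n(F_m).$$
Any continuous class $\beta$ of this product yields a characteristic class $\sigma^*\beta$ with $\|\sigma^*\beta\|\leq\|\beta\|$.

\begin{thmintro}\label{thm:Lie}
Let $\alpha\in\HH^q(\SL_n(F))$ with $q<n$, and let $0\leq C<\infty$. The following are equivalent.
\begin{enumerate}[label=\upshape(\roman*)]
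\item $\|\alpha\|\leq C$.
\item For every finitely generated subfield $k\se F$, there are $\sigma$ and $\beta$ as above such that $\|\beta\|\leq C$ and $\alpha=\sigma^*\beta$ on $\SL_n(k)$.
\end{enumerate}
\end{thmintro}

Every flat bundle over a finite complex is defined over a finitely generated field, and $\beta$ is represented by a measurable strict cocycle by~\cite{Monod_lift}. In this sense the lifted cocycles and their Galois conjugates give all bounded characteristic classes of degree below $n$, together with their exact norms.

\medskip
In the first interesting degree, the answer takes a closed form. Let $b$ be the Borel class generating $\Hc^3(\SL_n(\CC))$. It is bounded, and its norm was computed by Bucher--Burger--Iozzi~\cite{BBI}. By Theorem~\ref{thm:zero}, the class $\sigma^*b$ attached to an automorphism $\sigma$ of $\CC$ depends only on the image of $\sigma$ in $\Gal(\overline\QQ/\QQ)$. Call a signed measure on this group \emph{odd} if left translation by complex conjugation changes its sign.

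\begin{cor}\label{cor:three}
For $n\geq4$, the assignment
$$\mu\ \longmapsto\ \alpha_\mu=\int_{\Gal(\overline\QQ/\QQ)}\sigma^*b\ d\mu(\sigma)$$
is a bijection from the odd signed Radon measures onto the bounded classes in $\HH^3(\SL_n(\CC))$. Moreover, $\|\alpha_\mu\|=\|b\|\cdot\|\mu\|$.
\end{cor}

\subsection{Positive characteristic}
A field of positive characteristic has no embedding into $\CC$, so that one expects no bounded characteristic class at all. More is true.

\begin{thmintro}\label{thm:p}
Let $k$ be any field of positive characteristic. Then
$$\Hb^q(\SL_n(k))=0 \quad (0<q<n), \qquad \Hb^q(\GL_n(k))=0\quad(0<q\leq n).$$
\end{thmintro}

This applies for instance to $\FF_p(t_1,\ldots,t_d)$, and to $\FF_p(\!(t)\!)$ deprived of its topology. The proof extends to rings, including all finitely generated commutative $\FF_p$-algebras.

\begin{cor}\label{cor:rings}
Let $R$ be a commutative $\FF_p$-algebra of finite Bass stable rank and let $q>0$. Then $\Hb^q(\GL_n(R))=0$ for all sufficiently large $n$.
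\end{cor}

\subsection{Notes on earlier work}
When $k$ is a \emph{global} field, Monod~\cite{Monod_S,Monod_flat} identified $\Hb^q(\SL_n(k))$ in every degree with the continuous bounded cohomology at the Archimedean places. In particular, Theorem~\ref{thm:p} is due to him for finite extensions of $\FF_p(t)$. His method uses that $\SL_n(k)$ is a lattice in a locally compact group, namely the adelic one. It does not apply to $\CC$, to $\QQ(t)$ or to $\FF_p(s,t)$.

For general fields and rings, Kastenholz--Sroka~\cite{KS} proved that the bounded cohomology of $\GL_n$ stabilises; Theorem~\ref{thm:p} and Corollary~\ref{cor:rings} supply the stable value in positive characteristic. The union of all the groups $\GL_n(R)$ is boundedly acyclic for every ring~\cite{CFLM}, but that says nothing about any fixed $n$, as the class $b$ shows.

The rigidity of continuous classes goes back to Cheeger--Simons~\cite{CS}. A well-known rigidity conjecture, which arises in the study of scissors congruence, asks whether all of $\HH_3(\SL_2(\CC))$ is defined over $\overline\QQ$; see~\cite{Dupont01}. Proposition~\ref{prop:alg} below establishes a statement of this type for the stable homology in every degree, modulo classes of norm zero. Our argument adapts the proof of Suslin's rigidity theorem for $K$-theory with finite coefficients~\cite{Suslin83}. Where he uses that Jacobians are divisible, we use that all their points are represented by divisors of bounded size.

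\smallskip
Two things are not achieved here. We do not reach the degrees beyond those stated. In characteristic zero, we describe the image of $\Hb^q\to\HH^q$ but not its kernel. Both points are taken up in Section~\ref{sec:rems}.

\section{Preliminaries}\label{sec:prelim}
We need a stability statement with a sharper range than that of~\cite{KS}. The proof uses configurations in general position, as in~\cite{Suslin84}; compare~\cite{Monod_stab} for continuous bounded cohomology and~\cite{MN} for the use of an ultrafilter. Define $j\colon\GL_{n-1}\to\SL_n$ by $j(g)=\diag(g,\det g\inv)$.

\begin{lem}\label{lem:stab}
Let $k$ be an infinite field, $n\geq2$ and $q<n$. Then both maps
$$\Hb^q(\GL_n(k))\lra\Hb^q(\SL_n(k))\xrightarrow{\ j^*\ }\Hb^q(\GL_{n-1}(k))$$
are isomorphisms, and their composition is the usual restriction.
\end{lem}

\begin{proof}
We shall use that a surjection with amenable kernel induces an isomorphism in bounded cohomology, and the Eckmann--Shapiro lemma; see~\cite{Monod_book}.

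Let $G$ be $\GL_n(k)$ or $\SL_n(k)$. Let $X_s$ be the set of $(s+1)$-tuples of lines in $k^n$ of which any $n$ or fewer are independent, and let $E^s\se\ell^\infty(X_s)$ be the space of alternating functions. Since $k$ is infinite, there is an ultrafilter $\sU$ on $X_0$ containing the complement of every hyperplane. The formula
$$(hf)(x_1,\ldots,x_s)=\Lim_{y,\sU}f(y,x_1,\ldots,x_s)$$
defines a bounded contracting homotopy for $0\to\RR\to E^0\to E^1\to\cdots$. The double complex of bounded cochains of $G$ with values in $E^\bullet$ therefore gives a first quadrant spectral sequence
$$E_1^{s,q}=\Hb^q(G,E^s)\ \Longrightarrow\ \Hb^{s+q}(G).$$

Let $s\leq n-1$. Then $G$ is transitive on $X_s$, and so $\Hb^q(G,\ell^\infty(X_s))=\Hb^q(G_s)$, where $G_s$ is the stabiliser of the tuple of lines spanned by the basis vectors $e_n,\ldots,e_{n-s}$. Let $V_s$ be the quotient of $k^n$ by the sum of these lines. The map $G_s\to\GL(V_s)$ is onto with solvable kernel, whence
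$$\Hb^q(G,\ell^\infty(X_s))=\Hb^q(\GL(V_s)).$$
If $s\geq1$, the transposition of the first two coordinates acts on this space through conjugation by the element $w\in G$ with $we_n=e_{n-1}$, $we_{n-1}=-e_n$ and fixing the other basis vectors. But $w$ is trivial on $V_s$, so the transposition acts trivially. As $E_1^{s,q}$ is a direct summand on which it acts by $-1$, we conclude that $E_1^{s,q}=0$ for $1\leq s\leq n-1$.

For $G=\GL_n(k)$, the same holds for $s=n$. Indeed $G$ is transitive on $X_n$ with abelian stabilisers, so that $\Hb^\bullet(G,\ell^\infty(X_n))$ consists only of the constant functions in degree zero.

Hence, for $q<n$, the edge map $\Hb^q(G)\to E_1^{0,q}=\Hb^q(G_0)$ is injective for both groups and surjective for $\GL_n(k)$. This edge map is the restriction. Now $j$ is a section of $G_0\to\GL(V_0)$ for both groups, and so is the usual inclusion in the case of $\GL_n(k)$. All sections induce the same isomorphism in bounded cohomology. Therefore $j^*$ is injective, and the composition in the statement is bijective and equal to the usual restriction. The lemma follows.
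\end{proof}

We now list the facts that we borrow from algebraic $K$-theory; a general reference is~\cite[Chapters~IV--V]{Weibel}. For a commutative ring $A$, let $\GL(A)$ be the union of the groups $\GL_r(A)$. From now on, $K_i(A)$ denotes Quillen's $K$-group \emph{tensored with $\RR$}.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K:MM} (Milnor--Moore.) Under block sum, $\HH_\bullet(\GL(A))$ is the free graded-commutative algebra on the subspaces $K_i(A)\se\HH_i(\GL(A))$ with $i\geq1$. This is natural in $A$.

\item\label{K:tr} For a field extension $k'/k$ of finite degree $e$, the transfer $\tr_{k'/k}\colon K_i(k')\to K_i(k)$ is induced by the homomorphisms $\GL_r(k')\to\GL_{re}(k)$. It commutes with base change and satisfies $\tr_{k'/k}(\xi_{k'})=e\,\xi$ for $\xi\in K_i(k)$.

\item\label{K:rec} (Weil reciprocity, due to Gillet~\cite{Gillet} in this generality.) If $\overline X$ is a smooth projective curve over $k$ and $\omega\in K_{i+1}(k(\overline X))$, then $\sum_x\tr_{k(x)/k}\partial_x\omega=0$. The sum is over the closed points and $\partial_x$ is the residue map.

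\item\label{K:stab} (Suslin~\cite{Suslin84}.) For an infinite field $k$ and $q\leq r$, the map $\HH_q(\GL_r(k))\to\HH_q(\GL(k))$ is an isomorphism.

\item\label{K:frob} (Hiller~\cite{Hiller}, Kratzer~\cite{Kratzer}.) If $A$ is an $\FF_p$-algebra and $i\geq1$, then the Frobenius endomorphism acts on $K_i(A)$ as the Adams operation $\psi^p$, and $K_i(A)$ is the direct sum of its eigenspaces for the eigenvalues $p,p^2,p^3,\ldots$
\end{enumerate}

\section{Proof of Theorem~\ref{thm:zero}}\label{sec:zero}
All fields in this section have characteristic zero. Call a class in $\HH_i(\GL(k))$ \textbf{null} if, for some \emph{fixed} $r$, it is represented by cycles of $\GL_r(k)$ of arbitrarily small norm. Let $\sN(k)$ be the graded subspace of null classes.

This subspace is an ideal. Indeed, let $z,z'$ be cycles of degrees $i,i'$ in $\GL_r(k)$ and $\GL_{r'}(k)$. Their product is represented by the shuffle product, a cycle of $\GL_{r+r'}(k)$ of norm at most $\binom{i+i'}{i}\|z\|\|z'\|$. By~\ref{K:tr}, the transfer sends null elements of $K_i(k')$ to null elements of $K_i(k)$.

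\begin{lem}\label{lem:curve}
Let $X=\Spec A$ be a smooth, geometrically connected affine curve over $k$, and let $x,y\colon A\to k$ be two rational points. Then $x_*\xi-y_*\xi$ is null for all $\xi\in K_i(A)$ with $i\geq1$.
\end{lem}

\begin{proof}
For a closed point $v$ of $X$, put $\xi(v)=\tr_{k(v)/k}(v_*\xi)\in K_i(k)$, and extend this additively to divisors on $X$. Represent $\xi$ by a cycle $z$ of $\GL_r(A)$. If $E$ is an effective divisor of degree $d$ on $X$, then $E$ is a sum of at most $d$ closed points, each of degree at most $d$. Hence, by~\ref{K:tr},
\begin{equation}\label{eq:eff}
\xi(E)\text{ is represented by a cycle of $\GL_{rd}(k)$ of norm at most }d\|z\|.
\end{equation}

Let $\overline X$ be the smooth completion of $X$, of genus $g$, and let $S=\overline X\setminus X$, viewed as a reduced divisor. We claim that
\begin{equation}\label{eq:rec}
\xi(\dv f)=0\quad\text{whenever $f\in k(X)$ takes the value $1$ on $S$.}
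\end{equation}
Apply~\ref{K:rec} to $\omega=\{f\}\cdot\xi$. At a point $v$ of $X$, the residue is $\mathrm{ord}_v(f)\,v_*\xi$, up to a sign depending only on $i$. At a point $v$ of $S$, the function $f$ is a unit and the residue is $\pm\{f(v)\}\cdot\partial_v\xi=0$. This proves~\eqref{eq:rec}.

Fix $d=2g+\deg S$. For each integer $m\geq1$, consider the divisor
$$D_m=m(x-y)+d\,y,$$
which has degree $d$. Since $D_m-S$ has degree $2g$, we have $\HH^1(\overline X,\mathscr O(D_m-S))=0$. Therefore some section $f_m$ of $\mathscr O(D_m)$ takes the value $1$ on $S$. The divisor $E_m=D_m+\dv f_m$ is effective, has degree $d$ and is supported in $X$. By~\eqref{eq:rec}, $\xi(D_m)=\xi(E_m)$; that is,
$$m\,(x_*\xi-y_*\xi)=\xi(E_m)-\xi(d\,y).$$
By~\eqref{eq:eff}, the class $x_*\xi-y_*\xi$ is represented by a cycle of $\GL_{rd}(k)$ of norm at most $2d\|z\|/m$. Since $r$, $d$ and $z$ do not depend on $m$, it is null.
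\end{proof}

\begin{prop}\label{prop:rigid}
Let $A$ be a finitely generated commutative $k$-algebra and let $x,y\colon A\to k$ be rational points of the same connected component of $\Spec A$. Then $x_*-y_*$ maps $\HH_\bullet(\GL(A))$ into $\sN(k)$.
\end{prop}

\begin{proof}
Both $x_*$ and $y_*$ are algebra morphisms and $\sN(k)$ is an ideal. By~\ref{K:MM}, it suffices to consider $\xi\in K_i(A)$ with $i\geq1$.

The component in question has a rational point, so it is geometrically connected. Over an algebraic closure of $k$, the points $x$ and $y$ are thus joined by a finite chain of irreducible affine curves. The normalisations of these curves, their maps to $\Spec A$ and chosen lifts of the junction points and end-points are all defined over a finite extension $k'/k$. Applying Lemma~\ref{lem:curve} to the pull-back of $\xi$ to each curve and adding up, we find that $(x_*\xi-y_*\xi)_{k'}$ is null. Its transfer $[k':k]\,(x_*\xi-y_*\xi)$ is then null as well.
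\end{proof}

\begin{prop}\label{prop:alg}
The space $\HH_\bullet(\GL(k))$ is the sum of $\sN(k)$ and the image of $\HH_\bullet(\GL(k_0))$.
\end{prop}

\begin{proof}
This sum is a subalgebra, so it suffices to show that it contains each $\xi\in K_i(k)$ with $i\geq1$. Write $\xi=x_*\zeta$, where $x\colon A\to k$ is the inclusion of a finitely generated $\QQ$-subalgebra and $\zeta\in K_i(A)$.

Let $\overline k\supseteq\overline\QQ$ be an algebraic closure of $k$. As a $\overline k$-point, $x$ lies on an irreducible component of $\Spec(A\otimes\overline\QQ)$. This component remains irreducible over $\overline k$, and it has a $\overline\QQ$-point $y$. The homomorphism $y$ sends $A$ into a finite extension $k_1$ of $k_0$. Since $k_0$ is algebraically closed in $k$, the compositum $k'=k_1k$ is equal to $k_1\otimes_{k_0}k$.

Now $x$ and $y$ are rational points of the same connected component of $\Spec(A\otimes k')$. By Proposition~\ref{prop:rigid}, the class $\xi_{k'}-(y_*\zeta)_{k'}$ is null. By~\ref{K:tr}, its transfer to $k$ is
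$$[k':k]\,\xi-\big(\tr_{k_1/k_0}y_*\zeta\big)_k.$$
This class is null and its second term comes from $k_0$, as required.
\end{proof}

We can now prove the theorem; we may assume $0<q<n$. Lift $\alpha$ to $\Hb^q(\SL_n(k))$. By Lemma~\ref{lem:stab}, the lift extends to a compatible family of classes in $\Hb^q(\GL_r(k))$ for $r\geq n$. This family defines a linear form $\widetilde\alpha$ on $\HH_q(\GL(k))$ whose pull-back to $\SL_n(k)$ is $\alpha$. Being bounded on each $\GL_r(k)$, the form $\widetilde\alpha$ vanishes on $\sN(k)$.

Suppose that $\alpha$ vanishes on $\SL_n(k_0)$. By the last assertion of Lemma~\ref{lem:stab}, the restriction of $\widetilde\alpha$ to $\GL_{n-1}(k)$ is $j^*\alpha$. Hence $\widetilde\alpha$ vanishes on $\HH_q(\GL_{n-1}(k_0))$, and thus on $\HH_q(\GL(k_0))$ by~\ref{K:stab}. Proposition~\ref{prop:alg} gives $\widetilde\alpha=0$, proving~(i).

For~(ii), let $A$ be the coordinate ring of $\Hom(\pi,\SL_n)$ and let $u\colon\pi\to\SL_n(A)$ be the universal representation. Then $\varrho=x\circ u$ and $\varrho'=y\circ u$ for points $x,y$ as in Proposition~\ref{prop:rigid}. For each $z\in\HH_q(\pi)$ we obtain
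$$\langle\varrho^*\alpha-\varrho'^*\alpha,z\rangle=\widetilde\alpha\big((x_*-y_*)u_*z\big)=0.$$
This completes the proof.

\section{Proof of Theorem~\ref{thm:Lie}}\label{sec:Lie}
Every cycle is defined over a finitely generated field. Hence (ii) implies~(i) by the Hahn--Banach description of the norm. We turn to the converse and assume that $\alpha$ is bounded.

For a number field $K$, put $G_K=\SL_n(K\otimes_\QQ\RR)$. This is the product of the groups $\SL_n(K_v)$ over the Archimedean places $v$. A theorem of Borel--Yang~\cite{BY} states that the restriction
\begin{equation}\label{eq:BY}
\Hc^\bullet(G_K)\lra\HH^\bullet(\SL_n(K))
\end{equation}
is an isomorphism. Thus, for each number field $K\se F$, there is a unique $\beta_K\in\Hc^q(G_K)$ which agrees with $\alpha$ on $\SL_n(K)$. By uniqueness, $\beta_L$ restricts to $\beta_K$ when $K\se L\se F$.

\begin{lem}\label{lem:norm}
We have $\|\beta_K\|\leq\|\alpha\|$ for every number field $K\se F$.
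\end{lem}

\begin{proof}
We shall find a cocompact lattice on which $\beta_K$ is computed by $\alpha$.

Let $\ell\equiv1\pmod{2n}$ be a prime unramified in $K$. Let $L$ be the compositum of $K$ with the subfield of degree $n$ of the $\ell$th cyclotomic field. That subfield is totally real and linearly disjoint from $K$. Hence $L\se F$, the extension $L/K$ is cyclic of degree $n$, and every Archimedean place of $K$ splits completely in $L$.

Choose $a\in K^\times$ of valuation one at a prime that is inert in $L$. The cyclic algebra $\Delta$ defined by $L/K$ and $a$ is a central division algebra of degree $n$ over $K$. It is split by $L$, and hence at all Archimedean places. Fix an isomorphism $\Delta\otimes_KL\cong M_n(L)$.

By the Skolem--Noether theorem at each Archimedean place of $L$, there is $g\in\GL_n(L\otimes\RR)$ such that
$$\Delta\otimes\RR=g\,M_n(K\otimes\RR)\,g\inv\quad\text{inside }M_n(L\otimes\RR).$$
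Since $\GL_n(L)$ is dense in $\GL_n(L\otimes\RR)$, we can modify the chosen isomorphism so that $g$ lies in the identity component. After multiplying by a central element, we have $g\in G_L$.

The group $\Gamma$ of units of reduced norm one in an order of $\Delta$ is a cocompact lattice in $H=gG_Kg\inv$, and it is contained in $\SL_n(L)$. Restriction to a cocompact lattice preserves the norm of continuous classes, because the transfer is a left inverse that does not increase norms. Inner automorphisms act trivially on cohomology. Therefore
$$\|\beta_K\|=\big\|\beta_L|_H\big\|=\big\|\beta_L|_\Gamma\big\|=\big\|\alpha|_\Gamma\big\|\leq\|\alpha\|.\qedhere$$
\end{proof}

Let now $k\se F$ be finitely generated, so that $k_0$ is a number field. If $F=\CC$, put $K=k_0(\sqrt{-1})$; then $K$ has no real embedding. If $F=\RR$, put $K=k_0(\sqrt c)$, where $c\in k_0$ is positive but becomes negative under every other real embedding of $k_0$. Then each real embedding of $K$ restricts to the inclusion on $k_0$.

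Let $v_j\colon K\to F_j$, for $1\leq j\leq m$, represent the Archimedean places of $K$. The restriction of $v_j$ to $k_0$ extends to an embedding $\sigma_j\colon F\to F_j$. When $F_j=\RR$ we take the identity; when $F_j=\CC$ we use that any embedding $k_0\to\CC$ extends to an automorphism of $\CC$.

With $\beta=\beta_K$, the class $\alpha-\sigma^*\beta$ vanishes on $\SL_n(k_0)$ by construction. It is bounded by Lemma~\ref{lem:norm}. Theorem~\ref{thm:zero}(i) shows that it vanishes on $\SL_n(k)$. Since $\|\beta\|\leq\|\alpha\|$, the proof is complete.

\section{Proof of Theorem~\ref{thm:p}}\label{sec:p}
Let $\Phi$ denote the Frobenius endomorphism and the maps that it induces. It expands homology by~\ref{K:frob}, but it does not increase norms. This already excludes stable bounded characteristic classes. To reach all of the bounded cohomology, we need the expansion to be witnessed by a \emph{bounded} chain homotopy. We obtain one by the method of acyclic models, since a homotopy that is natural in the ring is automatically bounded.

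\begin{prop}\label{prop:frob}
Given a prime $p$ and integers $n,q\geq1$, there is $N\geq n$ such that the restriction
$$\Hb^q(\GL_N(R))\lra\Hb^q(\GL_n(R))$$
vanishes for every commutative $\FF_p$-algebra $R$.
\end{prop}

\begin{proof}
Let $\sP$ be the set of finite products of polynomials $T-p^e$ with $e\geq1$. By~\ref{K:MM} and~\ref{K:frob}, for any commutative $\FF_p$-algebra $A$ and any $i\geq1$,
\begin{equation}\label{eq:kill}
\text{each class in $\HH_i(\GL(A))$ is annihilated by $Q(\Phi)$ for some $Q\in\sP$.}
\end{equation}

Let $C_i(G)=\RR[G^i]$ be the inhomogeneous bar complex. The functor $R\mapsto\GL_n(R)^i$ is represented by a commutative $\FF_p$-algebra $A_i$, with a universal element $u_i\in\GL_n(A_i)^i$. Thus every basis element of $C_i(\GL_n(R))$ is $f_*u_i$ for a unique $f\colon A_i\to R$. Any chain $w\in C_{i+1}(\GL(A_i))$ therefore defines linear maps
$$h\colon C_i(\GL_n(R))\lra C_{i+1}(\GL(R)),\qquad h(f_*u_i)=f_*w,$$
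which are natural in $R$, and all natural maps arise in this way. Such a map has norm at most $\|w\|$, and it ranges in $C_{i+1}(\GL_N(R))$ for some $N$ independent of $R$.

We claim that for each $q\geq0$ there are $P\in\sP$ and natural maps $h_0=0,h_1,\ldots,h_q$ such that
\begin{equation}\label{eq:htpy}
P(\Phi)=\partial h_i+h_{i-1}\partial\quad\text{on }C_i(\GL_n(R))\text{ for }1\leq i\leq q.
\end{equation}
For $q=0$, take $P=1$. Assume the claim for $q$ and consider
$$z=P(\Phi)u_{q+1}-h_q\partial u_{q+1}\ \in\ C_{q+1}(\GL(A_{q+1})).$$
This is a cycle: for $q\geq1$ by~\eqref{eq:htpy}, and for $q=0$ because all $1$-chains are cycles. By~\eqref{eq:kill}, we can write $Q(\Phi)z=\partial w$ with $Q\in\sP$. Replace $P$ by $QP$ and $h_i$ by $Q(\Phi)h_i$ for $i\leq q$, and let $h_{q+1}$ be the natural map defined by $w$. The identities in degrees up to $q$ persist since $\Phi$ is a chain map. The identity in degree $q+1$ holds on $u_{q+1}$, and hence everywhere by naturality. The claim follows.

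Choose $N\geq n$ such that $h_{q-1}$ and $h_q$ range in chains of $\GL_N(R)$. Let $c$ be a bounded $q$-cocycle on $\GL_N(R)$ and let $c'$ be its restriction to $\GL_n(R)$. By~\eqref{eq:htpy},
$$P(\Phi^*)\,c'=d\,(c\circ h_{q-1}),$$
and the cochain $c\circ h_{q-1}$ is bounded. On the Banach spaces of bounded cochains of $\GL_n(R)$, the chain map $\Phi^*$ has norm at most one. Each $\Phi^*-p^e$ is thus invertible by the geometric series, and its inverse is a chain map. Hence $c'$ is the coboundary of the bounded cochain $P(\Phi^*)\inv(c\circ h_{q-1})$.
\end{proof}

Theorem~\ref{thm:p} is trivial for finite fields. Let $k$ be infinite and $0<q\leq n$. The restriction $\Hb^q(\GL_N(k))\to\Hb^q(\GL_n(k))$ is onto for all $N\geq n$ by Lemma~\ref{lem:stab}, and it is zero for some $N$ by Proposition~\ref{prop:frob}. Thus $\Hb^q(\GL_n(k))=0$. The statement for $\SL_n(k)$ follows from another application of Lemma~\ref{lem:stab}.

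\section{Proof of the corollaries and of the remark}\label{sec:cor}
\begin{proof}[Proof of Corollary~\ref{cor:three}]
Let $z$ be a $3$-cycle of $\SL_n(\CC)$, defined over a finitely generated field $k$. By Theorem~\ref{thm:zero}(i), the number $\langle\sigma^*b,z\rangle$ depends only on the restriction of $\sigma$ to the number field $k_0$. It is therefore a locally constant function on $\Gal(\overline\QQ/\QQ)$, bounded by $\|b\|\|z\|$. Integrating this function defines $\alpha_\mu$ and shows $\|\alpha_\mu\|\leq\|b\|\|\mu\|$.

Conversely, let $\alpha$ be bounded and let $K$ be a totally imaginary number field, with places represented by $v_1,\ldots,v_m\colon K\to\CC$. The continuous cohomology of $\SL_n(\CC)$ vanishes in degrees one and two. By the K\"unneth formula, the class $\beta_K$ of Section~\ref{sec:Lie} is $\sum_ja_j\,\mathrm{pr}_j^*b$ for unique real numbers $a_j$.

Complex conjugation changes the sign of $b$. Hence there is a unique odd measure $\mu_K$ on the finite set $\Hom(K,\CC)$ such that $\alpha=\int v^*b\,d\mu_K(v)$ on $\SL_n(K)$. It has mass $a_j/2$ at $v_j$ and $-a_j/2$ at $\overline{v_j}$.

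Embed $\SL_n(\CC)$ diagonally into $G_K$, applying complex conjugation in those coordinates where $a_j<0$. The pull-back of $\beta_K$ is $\sum_j|a_j|\,b$. By Lemma~\ref{lem:norm},
$$\|b\|\,\|\mu_K\|\leq\|\beta_K\|\leq\|\alpha\|.$$
By uniqueness, the measures $\mu_K$ form a projective system. Being uniformly bounded, they come from a unique odd Radon measure $\mu$ on $\Gal(\overline\QQ/\QQ)$, and $\|b\|\|\mu\|\leq\|\alpha\|$. The classes $\alpha$ and $\alpha_\mu$ agree on $\SL_n(\overline\QQ)$, so they are equal by Theorem~\ref{thm:zero}(i). The uniqueness of each $\mu_K$ gives the uniqueness of $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
For a ring $R$ of finite stable rank and fixed $q$, the restriction $\Hb^q(\GL_{n+1}(R))\to\Hb^q(\GL_n(R))$ is an isomorphism for all sufficiently large $n$, by the theorem of Kastenholz--Sroka~\cite{KS}. It remains to apply Proposition~\ref{prop:frob}.
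\end{proof}

We finally justify Remark~\ref{rem:sharp}. For $n$ even, the Euler class $\varepsilon$ is a non-zero element of $\Hc^n(\SL_n(\RR))$, and it is bounded; see~\cite{BM}. By~\eqref{eq:BY}, it does not vanish on $\SL_n(\QQ)$. Let $\tau>0$ be transcendental, and let $\varepsilon_\pm$ be the pull-backs of $\varepsilon$ to $\SL_n(\QQ(t))$ under $t\mapsto\pm\tau$. These two classes are bounded and non-zero, and they agree on $\SL_n(\QQ)$. Conjugation by $\diag(t,1,\ldots,1)$ fixes $\varepsilon_+$ and changes the sign of $\varepsilon_-$. Hence $\varepsilon_+\neq\varepsilon_-$.

\section{Remarks on the proofs}\label{sec:rems}
\noindent
(a)~Proposition~\ref{prop:alg} also has consequences for other classical groups, such as those carrying the Toledo and Pontryagin classes.

\begin{prop}
Let $F$ be $\RR$ or $\CC$, and let $G(F)$ be the union of the groups $\mathbf{Sp}_{2n}(F)$, or of the groups $\mathbf O_{n,n}(F)$. A class in $\HH^q(G(F))$ which is bounded on each term of the union is determined by its restriction to $G(F_0)$.
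\end{prop}

\begin{proof}
As in~\ref{K:MM}, the algebra $\HH_\bullet(G(F))$ is generated by the homotopy groups of the $H$-space $BG(F)^+$. By Karoubi's periodicity theorem~\cite{Karoubi}, the cokernel of the hyperbolic map $K_i(F)\to\pi_i(BG(F)^+)\otimes\RR$ is either zero or naturally isomorphic to $W(F)\otimes\RR$, according to the value of $i$ modulo~$4$. Here $W$ denotes the Witt group. The same holds for $F_0$, and $W(F_0)=W(F)$. Together with Proposition~\ref{prop:alg}, this shows that each generator is the sum of a null class and a class coming from $G(F_0)$. As before, the null classes form an ideal, on which the given class vanishes.
\end{proof}

\medskip
\noindent
(b)~The restriction on the degree is used only to pass between $\SL_n$ and $\GL$. That passage is essential to our method, because transfers and Adams operations both increase the size of matrices. Remark~\ref{rem:sharp} is no obstacle to extending Theorems~\ref{thm:Lie} and~\ref{thm:p}.

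\begin{question}
Does Theorem~\ref{thm:Lie} hold in all degrees?
\end{question}

\begin{problem}
Decide whether $\SL_2(\FF_p(s,t))$ is boundedly acyclic.
\end{problem}

\medskip
\noindent
(c)~In contrast to Theorem~\ref{thm:p}, Theorem~\ref{thm:zero}(i) becomes false if $\HH^q$ is replaced by $\Hb^q$. Let $\sigma$ be an automorphism of $\CC$ which fixes $\overline\QQ$ and sends some real number to a non-real one. Let $b_{\mathrm b}$ be the bounded Borel class of~\cite{BBI}. Then $\sigma^*b_{\mathrm b}-b_{\mathrm b}$ vanishes on $\SL_n(\overline\QQ)$. On $\SL_2(\CC)$, it is given by a non-zero multiple of the strict cocycle $D\circ\sigma-D$. This function is non-zero because $D$ vanishes exactly on the real line. It is not a coboundary, because every invariant alternating function of three points of the projective line is zero.

Thus transcendental numbers are seen by bounded cohomology, although not by bounded characteristic classes. The first open case can be stated without any cohomology.

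\begin{question}
Is every bounded solution $\CC\setminus\{0,1\}\to\RR$ of the five-term equation a pointwise limit of a uniformly bounded net of linear combinations of the functions $D\circ\sigma$?
\end{question}

\end{document}
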